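\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\KK}{\mathfrak{K}_{\A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\SL}{\operatorname{SL}(2,\Z)}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ff}{\mathfrak{f}}

\title{Rational Conformal Nets, Modular Forms\\ and a Gap above Central Charge One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the central charges of rational chiral conformal field theories by means of the spectral theory of modular curves. We prove that no modular conformal net on $S^1$ has central charge in the interval $(1,41/40]$, and that no strongly rational vertex operator algebra, unitary or not, has effective central charge in this interval. No bound on the number of sectors or on the $\mu$-index is assumed. In particular, the known lists for $c\le 1$ contain all unitary strongly rational vertex operator algebras with $c\le 41/40$. We obtain corresponding gaps above $c=3/2$ for superconformal nets, and above $c_U+1$ for theories containing a rational subtheory of central charge $c_U$. The proofs rest on a vanishing theorem which is uniform in the level: a modular form of weight $1/2$ on a congruence subgroup whose poles at the cusps have order at most $1/960$ has no poles at all.
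\end{abstract}

\section*{Introduction}

Chiral conformal field theory (CFT) has two established mathematical descriptions, by conformal nets of von Neumann algebras on $S^1$ and by vertex operator algebras (VOAs), see \cite{CKLW18} for their relation. In both, a distinguished role is played by the rational theories, namely the completely rational nets of \cite{KLM01} and the strongly rational VOAs. Their classification is a central problem of the subject, and it is natural to proceed by increasing values of the central charge $c$.

For $c<1$ unitarity forces $c=1-6/m(m+1)$ \cite{FQS84}. Kawahigashi and Longo classified all conformal nets in this range \cite{KL04}; see \cite{DL15} for VOAs, and \cite{CKL08} for superconformal nets with $c<3/2$. At $c=1$ the Virasoro net is no longer rational and other methods are needed. Kiritsis \cite{Kir89} observed that the characters of a rational theory with $c=1$ become holomorphic modular forms of weight $1/2$ after multiplication by the Dedekind function $\eta$, so that the theorem of Serre and Stark \cite{SS77} applies to them. Xu \cite{Xu05} classified the nets with $c=1$ under a spectrum condition, and the classification of rational VOAs with $c=1$ was recently completed in \cite{CGG26,GR26,XuS26}.

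For $c>1$ every value of $c$ is allowed by the representation theory of the Virasoro algebra, and one has to rely on the superselection structure. Carpi, Conti, Hillier and Weiner \cite{CCHW13} gave a K-theoretical description of this structure. They associated to a completely rational net $\A$ with $n$ sectors a C*-algebra $\KK$ such that $K_0(\KK)\simeq\Z^n$ carries the regular representation of the fusion rules. The algebra $\KK$ itself depends only on $n$. However, the spectral projections of the conformal Hamiltonian define classes in $K_0(\KK)$, and their generating series is the vector of characters of $\A$. When $n$ is small, this vector can be studied through modular differential equations. But $n$ is not bounded in terms of $c$, as the lattice models with $c=1$ already show.

This leaves open the first question about the range $c>1$. Do rational theories exist with central charge arbitrarily close to $1$ from above? The smallest value known to us in the unitary case is $8/7$, the central charge of the $\Z_5$ parafermions, but as far as we know no interval above $1$ has been excluded. The situation resembles that of subfactors. There, every index above $4$ is realized by Temperley--Lieb subfactors, while Haagerup \cite{Haa94} found an interval above $4$ without subfactors of finite depth.

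In this paper we show that there is such a gap for the central charge. If $\A$ is a modular net in the sense of \cite{KL05}, then
\[
c\le 1\qquad\text{or}\qquad c>41/40
\]
(Theorem \ref{th:nets}). The same alternative holds for the effective central charge of every strongly rational VOA, with no unitarity assumption (Theorem \ref{th:VOA}). Consequently the classification of unitary strongly rational VOAs is complete up to $c=41/40$ (Corollary \ref{cor:class}). The gap persists relative to an arbitrary rational subtheory (Theorem \ref{th:relative}), and it reappears above $c=3/2$ for superconformal nets (Theorem \ref{th:fermi}).

Let us describe the argument. The kernel of the action of $\SL$ on $K_0(\KK)\otimes\C$ is a congruence subgroup \cite{NS10,DLN15}. Hence $\eta$ times the vacuum character is a form of weight $1/2$ on a modular curve, and its largest pole has order $(c-1)/24$. We have no control over the level of this curve. What we do have is a spectral gap for its Laplacian of weight $1/2$ that is independent of the level, and the eigenspace below this gap consists exactly of the forms without poles. We subtract a suitable form without poles and cut off the difference near the cusps. If the poles are small, the cutoff can be made so slowly that the spectral gap is violated, unless the difference is zero (Theorem \ref{th:small}). The unknown Fourier coefficients enter only through a monotone function, and this is why the estimate is uniform.

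The use of eigenvalue bounds to exclude functions of small degree on modular curves goes back to Zograf \cite{Zog91} and Abramovich \cite{Abr96}. Together with Kiritsis' observation, these are the closest precedents known to us. Their arguments are in weight $0$ and concern the total degree. They do not detect the threshold $c=1$.

Finally, we point out two limits of our results. The constant $41/40$ is not claimed to be optimal, and we do not decide whether $8/7$ is the next unitary value, see Remark \ref{rem:sharp}. Moreover, for nets we assume modularity. This holds for the nets associated with unitary strongly rational VOAs, and it is conjectured for all completely rational nets, cf.\ \cite{GF93,KL05}.

\section{Preliminaries on rational theories}\label{sec:prelim}

Points of the upper half-plane $\HH$ are written $\tau=x+iy$. We put $q^s=e^{2\pi i s\tau}$, $d\mu=y^{-2}dx\,dy$ and $\eta=q^{1/24}\prod_{m\ge1}(1-q^m)$. The function $y^{1/2}|\eta|^2$ is invariant under $\SL$. We denote by $\Gamma(N)$ the principal congruence subgroup of level $N$, and we set $X_N=\Gamma(N)\backslash\HH$.

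\begin{definition}\label{def:pole}
A \emph{modular function} of level $N$ is a $\Gamma(N)$-invariant holomorphic function $f$ on $\HH$ such that, for every $\gamma\in\SL$, the expansion
\[
f(\gamma\tau)=\sum_{s\in\frac1N\Z}a_\gamma(s)q^s
\]
has only finitely many negative exponents. Its \emph{pole order} is
\[
p(f):=\sup\{-s:\ a_\gamma(s)\neq0\text{ for some }\gamma\in\SL\}.
\]
\end{definition}

Poles are always measured in $q$, not in a local parameter of $X_N$. Thus $p(f)$ does not change when $N$ is replaced by a multiple.

\subsection*{Modular nets}

Our conventions for conformal nets are those of \cite{CCHW13}. In particular, nets are local and diffeomorphism covariant. Let $\A$ be a completely rational net with central charge $c$. We label its sectors by $\lambda$, with $0$ for the vacuum. The conformal Hamiltonian $L_0^\lambda$ has lowest eigenvalue $h_\lambda\ge0$, and $h_0=0$. The sectors form a modular tensor category \cite{KLM01}, whose twists are $e^{2\pi i h_\lambda}$ \cite{GL96}. We denote by $S$ its unitary S-matrix \cite{Reh90}, and we put $T=\operatorname{diag}(e^{2\pi i(h_\lambda-c/24)})$. Then $S^2$ is the conjugation matrix, and $(ST)^3$ is a scalar multiple of $S^2$.

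The algebra $\KK$ of \cite{CCHW13} is a direct sum of copies of the compact operators, one for each sector. Suppose that the characters
\[
\chi_\lambda(\tau):=\Tr q^{L_0^\lambda-c/24}
\]
converge on $\HH$. Then the eigenprojections $P_h$ of $\bigoplus_\lambda L_0^\lambda$ belong to $\KK$, and the $\chi_\lambda$ are the components of
\[
\chi(\tau)=\sum_h q^{h-c/24}\,[P_h]\ \in\ K_0(\KK)\otimes\C .
\]

\begin{definition}[\cite{KL05}]
The completely rational net $\A$ is \emph{modular} if its characters converge and $\chi(-1/\tau)=S\chi(\tau)$.
\end{definition}

\begin{proposition}\label{prop:net}
Let $\A$ be a modular net. Then its characters are modular functions, and $p(\chi_0)=c/24$.
\end{proposition}

\begin{proof}
We have $\chi(\tau+1)=T\chi(\tau)$. Hence both $S^2$ and $(ST)^3$ fix the nonzero function $\chi$, so that $(ST)^3=S^2$. Thus $S$ and $T$ define a linear representation $\rho$ of $\SL$, with $\chi(\gamma\tau)=\rho(\gamma)\chi(\tau)$. It lifts the projective representation of a modular tensor category. By \cite[Theorem II]{DLN15}, which extends \cite{NS10}, the kernel of every such lift is a congruence subgroup. Finally, each $\chi_0(\gamma\tau)$ is a linear combination of characters. Its exponents are therefore at least $-c/24$, and this value occurs for $\gamma=1$.
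\end{proof}

\subsection*{Vertex operator algebras}

A VOA $V$ is \emph{strongly rational} if it is simple, self-dual, of CFT type, rational and $C_2$-cofinite. It then has finitely many simple modules $W_\lambda$. Their lowest weights $h_\lambda$ and the central charge $c$ are rational numbers. The \emph{effective central charge} is $\tilde c:=c-24\min_\lambda h_\lambda$. For $v\in V$, let $o(v)$ be the zero mode of $v$ and put
\[
Z_\lambda(v,\tau):=\Tr_{W_\lambda}o(v)q^{L_0-c/24}.
\]
We need the following result of Zhu \cite{Zhu96} and of Dong, Lin and Ng \cite[Theorem I]{DLN15}. Here $L[0]$ is Zhu's grading operator, a fixed linear combination of the $L_m$ with $m\ge0$.

\begin{theorem}\label{th:Zhu}
Let $V$ be strongly rational. The functions $Z_\lambda(v,\cdot)$ are holomorphic on $\HH$. There is a representation $\rho_V$ of $\SL$, whose kernel is a congruence subgroup, such that
\[
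Z_\lambda(v,\gamma\tau)=j(\gamma,\tau)^k\sum_{\lambda'}\rho_V(\gamma)_{\lambda\lambda'}Z_{\lambda'}(v,\tau)
\]
whenever $L[0]v=kv$, where $j(\gamma,\tau)$ is the usual automorphy factor of weight one.
\end{theorem}

Suppose that $V$ is also unitary. By \cite{OAI26}, all its simple modules are unitary, so that $\tilde c=c$. The same work shows that $V$ generates a completely rational net with the same braided category of representations. This net is modular by Theorem \ref{th:Zhu} and \cite{Hua08}. We use \cite{OAI26} only to specialize our theorems to unitary VOAs.

\section{Modular functions with small poles}\label{sec:small}

Throughout this section $N$ is a multiple of $24$. Then $\eta$ transforms under $\Gamma(N)$ with the standard theta multiplier of weight $1/2$. We also fix
\[
\nu:=\frac7{128},\qquad \delta:=\frac1{16}-\nu^2,\qquad \xi:=\frac1{960}.
\]

Consider the functions $\phi=y^{1/4}\eta k$, where $k$ is $\Gamma(N)$-invariant and
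\begin{equation}\label{eq:norm}
\|k\|^2:=\int_{X_N}|k|^2\,y^{1/2}|\eta|^2\,d\mu<\infty .
\end{equation}
They form the Hilbert space of square integrable automorphic forms of weight $1/2$ for $\Gamma(N)$. The Laplacian
\[
\Delta=-y^2(\partial_x^2+\partial_y^2)+\tfrac i2\,y\,\partial_x
\]
is essentially self-adjoint on the smooth elements with compact support in $X_N$ \cite{Roe66}. The arithmetic input of this paper is the following known theorem.

\begin{theorem}\label{th:gap}
For every $N$, the spectrum of $\Delta$ is contained in $\{3/16\}\cup[\,1/4-\nu^2,\infty)$.
\end{theorem}

We recall how it follows from the literature. The continuous spectrum is $[1/4,\infty)$ \cite{Roe66}. The residual spectrum, and the part of the cuspidal spectrum generated by unary theta series, contribute only the eigenvalue $3/16$, cf.\ \cite{GPS80}. For the remaining cusp forms one applies the Shimura correspondence in the form proved by Waldspurger \cite{Wal80,Wal91}. It associates to an eigenvalue $1/4-s^2$ with $s>0$ a cusp form of weight $0$ on a congruence subgroup, with eigenvalue $1/4-(2s)^2$. The bound of Kim and Sarnak \cite[Appendix 2]{Kim03} gives $2s\le7/64$. The version based on Selberg's bound, with $15/64$ in place of $1/4-\nu^2$, is in \cite{GS83,Sar84}.

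Let $\M_N$ be the finite-dimensional space of modular functions of level $N$ with pole order at most $1/24$. Thus $\eta\M_N$ is the space of holomorphic modular forms of weight $1/2$.

\begin{corollary}\label{cor:poincare}
Let $k$ be a Lipschitz function with compact support on $X_N$, orthogonal to $\M_N$ with respect to \eqref{eq:norm}. Then
\[
\delta\,\|k\|^2\le\int_{X_N}|2y\,\partial_{\bar\tau}k|^2\,y^{1/2}|\eta|^2\,d\mu .
\]
\end{corollary}

\begin{proof}
Integration by parts shows that the right-hand side is the quadratic form of $\Delta-3/16$, evaluated at $y^{1/4}\eta k$. The kernel of $\Delta-3/16$ therefore corresponds to the holomorphic $k$ with $\|k\|<\infty$. At a cusp, a term $q^s$ of $\eta k$ contributes $\int^\infty e^{-4\pi sy}y^{-3/2}dy$ to the norm, and this is finite exactly when $s\ge0$. So the kernel corresponds to $\M_N$. By Theorem \ref{th:gap}, $\Delta-3/16\ge\delta$ on its orthogonal complement.
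\end{proof}

We now construct the cutoff. Put $R:=11/2$, and for $0\le u\le R$ and $s\ge0$ define
\[
t(u):=2\pi\xi e^u,\qquad \Psi(s):=s-1+e^{-s},\qquad
\varphi(u):=e^{u/4-t(u)}\,\Psi(R-u).
\]
The function $\varphi$ is positive on $[0,R)$ and vanishes at $R$.

\begin{lemma}\label{lem:cutoff}
For every positive nonincreasing function $\ell$ on $[0,R]$ we have
\[
\int_0^R\big(\delta\varphi^2-\varphi'^2\big)\,e^{-u/2+2t}\,\ell\,du>0 .
\]
\end{lemma}

\begin{proof}
Write $\psi(u)=\Psi(R-u)$. Since $t'=t$, the integrand is $E\ell$, where
\[
E=\delta\psi^2-\big(\psi'+(\tfrac14-t)\psi\big)^2 .
\]
We proceed in two steps.

(1) \emph{The integral of $E$ is positive.} Expand the square and integrate the mixed term by parts, using $\psi(R)=0$. This gives
\begin{equation}\label{eq:E}
\int_0^RE\,du=\big(\tfrac14-t(0)\big)\psi(0)^2-\int_0^R\Big(\psi'^2+\big(\nu^2+\tfrac t2+t^2\big)\psi^2\Big)du .
\end{equation}
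We have $t(0)=\pi/480<0.0066$ and $\psi(0)>9/2$. Hence the first term on the right exceeds $0.2434\cdot20.25>4.928$.

In the second term we substitute $s=R-u$. Then $t=t(R)e^{-s}$, with $t(R)<1.602$. Direct integration gives
\[
\int_0^\infty e^{-s}\Psi^2\,ds=\frac56,\qquad \int_0^\infty e^{-2s}\Psi^2\,ds=\frac1{18},
\]
and we obtain
\begin{align*}
\int_0^R\psi'^2\,du&<R-\tfrac32+2e^{-R}<4.009,\\
\nu^2\int_0^R\psi^2\,du&<\nu^2\Big(\tfrac13\big((R-1)^3+1\big)+\tfrac12\Big)<0.094,\\
\int_0^R\tfrac t2\,\psi^2\,du&<\tfrac5{12}\,t(R)<0.668,\\
\int_0^Rt^2\psi^2\,du&<\tfrac1{18}\,t(R)^2<0.143 .
\end{align*}
These four bounds add up to $4.914$. Therefore \eqref{eq:E} is positive.

(2) \emph{The function $E$ changes sign only once.} On $[0,R)$ we have $E=\psi^2(\delta-r^2)$, where
\[
r(u)=\frac{\Psi'(R-u)}{\Psi(R-u)}-\frac14+t(u).
\]
The quotient $\Psi'/\Psi$ is decreasing, because $\Psi\Psi''-\Psi'^2=(1+s)e^{-s}-1<0$ for $s>0$. So $r$ is increasing. It tends to $+\infty$ as $u\to R$, and $-1/20<r(0)<0$, while $\sqrt\delta>1/5$. Hence there is $u_*\in(0,R)$ such that $E>0$ on $[0,u_*)$ and $E<0$ on $(u_*,R)$.

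Since $\ell$ is nonincreasing, it follows that $E\ell\ge\ell(u_*)E$ on all of $[0,R]$. The claim now follows from step (1).
\end{proof}

We can now prove the theorem on which all our applications depend.

\begin{theorem}\label{th:small}
Let $f$ be a modular function of any level. If $p(f)\le\frac1{24}+\frac1{960}$, then $p(f)\le\frac1{24}$.
\end{theorem}

\begin{proof}
We may assume that the level $N$ is a multiple of $24$. Let $\mathcal F=\{|x|\le1/2,\ |\tau|\ge1\}$ be the standard fundamental domain of $\SL$. Define $\Phi$ on $\mathcal F$ by
\[
\Phi(\tau):=\begin{cases}\varphi(0)&\text{if }y\le1,\\ \varphi(\log y)&\text{if }1\le y\le e^R,\\ 0&\text{if }y\ge e^R.\end{cases}
\]
The identifications of the sides of $\mathcal F$ preserve $y$. Hence $\Phi$ extends to an $\SL$-invariant function on $\HH$. On $X_N$ it is nonnegative, Lipschitz and compactly supported. The function $|2y\,\partial_{\bar\tau}\Phi|$ is also invariant. On $\mathcal F$ it equals $|\varphi'(\log y)|$ for $1<y<e^R$, and it vanishes for $y<1$ and for $y>e^R$.

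The form
\[
(k_1,k_2)\mapsto\int_{X_N}\Phi\,k_1\overline{k_2}\;y^{1/2}|\eta|^2\,d\mu
\]
is a scalar product on $\M_N+\C f$, because a holomorphic function cannot vanish on the open set $\{\Phi>0\}$ unless it is zero. Let $f_0$ be the projection of $f$ onto $\M_N$ for this scalar product, and put $k:=f-f_0$. Then $p(k)\le\frac1{24}+\xi$, and $\Phi k$ is orthogonal to $\M_N$ with respect to \eqref{eq:norm}. We have to show that $k=0$.

Since $k$ is holomorphic, $\partial_{\bar\tau}(\Phi k)=k\,\partial_{\bar\tau}\Phi$. Corollary \ref{cor:poincare} applied to $\Phi k$ therefore gives
\begin{equation}\label{eq:ineq}
\int_{\mathcal F}\big(\delta\Phi^2-|2y\,\partial_{\bar\tau}\Phi|^2\big)\,w\,d\mu\le0,
\qquad
w(\tau):=y^{1/2}\sum_\gamma|\eta(\tau)k(\gamma\tau)|^2 ,
\end{equation}
where $\gamma$ runs over $\pm\Gamma(N)\backslash\SL$. The bound on $p(k)$ means that
\[
\eta(\tau)k(\gamma\tau)=\sum_{s\in\frac1N\Z,\ s\ge-\xi}b_\gamma(s)q^s .
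\]
The function $w$ is $\SL$-invariant, and in particular it has period $1$ in $x$. Its mean over $[-1/2,1/2]$ thus equals its mean over $[0,N]$. By Parseval's identity,
\[
\int_{-1/2}^{1/2}w(x+iy)\,dx=y^{1/2}e^{4\pi\xi y}\,\ell(\log y),
\qquad
\ell(u):=\sum_\gamma\sum_{s\ge-\xi}|b_\gamma(s)|^2e^{-4\pi(s+\xi)e^u}.
\]
Suppose that $k\neq0$. Then $\ell$ is positive, and it is nonincreasing because $s+\xi\ge0$ in every term.

The part of $\mathcal F$ with $y<1$ contributes a nonnegative amount to the integral in \eqref{eq:ineq}, so we may omit it. On the remaining part we put $u=\log y$. Then $d\mu=e^{-u}dx\,du$ and $4\pi\xi y=2t(u)$, and we find
\[
\int_0^R\big(\delta\varphi^2-\varphi'^2\big)\,e^{-u/2+2t}\,\ell\,du\le0 .
\]
This contradicts Lemma \ref{lem:cutoff}. Hence $f=f_0\in\M_N$.
\end{proof}

\begin{remark}\label{rem:congruence}
The congruence property cannot be dropped. Let $\varkappa=16q^{1/2}+\dots$ be the Legendre modular function and let $\vartheta=\sum_{m\in\Z}q^{m^2/2}$. For every positive integer $r$, the function $\varkappa^{-1/r}\vartheta/\eta$ is holomorphic on $\HH$ and invariant under a subgroup of finite index in $\SL$. Its pole order is $\frac1{24}+\frac1{2r}$. So invariance under subgroups of finite index is not enough to produce a gap.
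\end{remark}

\section{The gap above central charge one}\label{sec:gap}

Since $24\,(\frac1{24}+\frac1{960})=\frac{41}{40}$, Theorem \ref{th:small} says that
\begin{equation}\label{eq:main}
24\,p(f)\notin(1,41/40]
\end{equation}
for every modular function $f$. We now apply this to characters.

\begin{theorem}\label{th:nets}
Let $\A$ be a modular conformal net on $S^1$ with central charge $c$. Then $c\le1$ or $c>41/40$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:net}, $\chi_0$ is a modular function with $24\,p(\chi_0)=c$. The claim follows from \eqref{eq:main}.
\end{proof}

\begin{theorem}\label{th:VOA}
Let $V$ be a strongly rational VOA with effective central charge $\tilde c$. Then $\tilde c\le1$ or $\tilde c>41/40$.
\end{theorem}

\begin{proof}
Let $f$ be the character of a simple module whose lowest weight is minimal. We apply Theorem \ref{th:Zhu} with $v$ the vacuum vector. It shows that $f$ is a modular function, and that every $f(\gamma\tau)$ is a linear combination of characters. All their exponents are at least $-\tilde c/24$, and this exponent occurs in $f$. Thus $24\,p(f)=\tilde c$, and \eqref{eq:main} applies.
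\end{proof}

Combining this with the classifications in \cite{DL15} and \cite{CGG26,GR26,XuS26}, we obtain the following.

\begin{corollary}\label{cor:class}
Let $V\neq\C$ be a unitary strongly rational VOA with $c\le41/40$. Then one of the following holds.
\begin{itemize}
\item[$(1)$] $c=1-6/m(m+1)$ for some $m\ge3$, and $V$ is one of the extensions of the minimal Virasoro VOA listed in \cite{DL15}.
\item[$(2)$] $c=1$, and $V$ is a lattice VOA $V_L$ of rank one, an orbifold $V_L^+$, or the orbifold of the $A_1$ lattice VOA by the tetrahedral, octahedral or icosahedral group.
\end{itemize}
\end{corollary}

\begin{proof}
As recalled in Section \ref{sec:prelim}, $\tilde c=c$. Hence $c\le1$ by Theorem \ref{th:VOA}, and the cited classifications apply.
\end{proof}

\begin{remark}\label{rem:sharp}
\begin{itemize}
\item[(1)] For $c\le1$, every unitary Virasoro VOA has a strongly rational conformal extension. For $1<c\le41/40$ none has a unitary one. In particular, no unitary rational CFT in two dimensions has left or right central charge in this interval, where rational means that the two chiral algebras are strongly rational.
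\item[(2)] The tensor product of the $(2,5)$ and $(2,9)$ minimal Virasoro VOAs has $\tilde c=\frac25+\frac23=\frac{16}{15}$. Hence the optimal width of the gap in Theorem \ref{th:VOA} lies between $1/40$ and $1/15$. Any proof that the next unitary value is $8/7$ would have to use unitarity in an essential way.
\item[(3)] Our argument uses rationality through the congruence property. It says nothing about nonrational extensions of the Virasoro nets with $c>1$.
\end{itemize}
\end{remark}

\section{Subtheories and supersymmetry}\label{sec:further}

Theorem \ref{th:small} requires neither positivity nor integrality of the Fourier coefficients. It can therefore be applied to modular functions that are not known to be characters of a rational theory. We give two such applications.

\subsection*{Rational subtheories}

Let $V$ be a strongly rational VOA with conformal vector $\omega$ and central charge $c$. Let $U\subset V$ be a vertex subalgebra which is a strongly rational VOA, with conformal vector $\omega_U\in V_2$ and central charge $c_U$. We assume that $\omega-\omega_U$ commutes with $U$. This is automatic for unitary subalgebras of unitary VOAs \cite{CKLW18}. Let $h'$ be the smallest eigenvalue of $L_0':=L_0-L_0^U$ on the simple $V$-modules; its existence is shown in the proof below. We do not assume that the commutant of $U$ is rational.

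\begin{theorem}\label{th:relative}
In this situation $c-c_U-24h'\notin(1,41/40]$. In particular, if $V$ is unitary and $U$ is a unitary subalgebra, then $c\notin(c_U+1,\,c_U+41/40]$.
\end{theorem}

\begin{proof}
Let $U_1,\dots,U_m$ be the simple $U$-modules. Every weak $U$-module is a direct sum of these \cite{ABD04}, so we can write
\[
W_\lambda=\bigoplus_{a=1}^m U_a\otimes M_{\lambda a}.
\]
The operator $L_0'$ acts on the multiplicity spaces $M_{\lambda a}$. Tensoring with a lowest weight vector of $U_a$ embeds $M_{\lambda a}$ into $W_\lambda$, with a constant shift of the grading. Hence $h'$ exists, and the branching functions
\[
b_{\lambda a}(\tau):=\Tr_{M_{\lambda a}}q^{L_0'-(c-c_U)/24}
\]
converge on $\HH$.

For $u\in U$ we have
\begin{equation}\label{eq:branch}
Z_\lambda(u,\tau)=\sum_a b_{\lambda a}(\tau)\,Z^U_a(u,\tau).
\end{equation}
The operators $L_j$ and $L_j^U$ agree on $U$ for $j\ge0$, so the two gradings $L[0]$ agree on $U$. We may thus apply Theorem \ref{th:Zhu} to both sides of \eqref{eq:branch} with the same weight.

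The lowest weight spaces of the $U_a$ are inequivalent simple modules of the Zhu algebra of $U$, so their traces are linearly independent. Hence there are $L[0]$-homogeneous $u_1,\dots,u_m\in U$ such that $\det\big(Z_a^U(u_i,\tau)\big)$ has a nonzero leading coefficient. We can therefore compare the coefficients of the $Z_a^U$, first for generic $\tau$ and then everywhere by continuity. For the matrix $b=(b_{\lambda a})$ this gives
\[
b(\gamma\tau)=\rho_V(\gamma)\,b(\tau)\,\rho_U(\gamma)^{-1},\qquad\gamma\in\SL .
\]
So every $b_{\lambda a}$ is a modular function, and its transforms are linear combinations of branching functions. The largest of their pole orders is $(c-c_U)/24-h'$. The first assertion now follows from \eqref{eq:main}.

In the unitary case, $\omega-\omega_U$ generates a unitary representation of the Virasoro algebra on each $W_\lambda$, with $L_0'$ bounded below. Hence $L_0'\ge0$. Since $L_0'$ annihilates the vacuum, $h'=0$.
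\end{proof}

For example, a unitary strongly rational VOA cannot have $3/2<c\le61/40$ if it has a unitary Virasoro subalgebra of central charge $1/2$. It cannot have $r+1<c\le r+41/40$ if it has a unitary lattice subalgebra of rank $r$.

\subsection*{Superconformal nets}

Let $\A$ be a modular net with a \emph{fermion}, that is, a sector $J$ of dimension one with $J^2$ the vacuum sector and $h_J\in\frac12+\Z$. The monodromy of $J$ with a sector $\lambda$ is the sign
\[
\epsilon_\lambda=-e^{2\pi i(h_{J\lambda}-h_\lambda)} .
\]
It satisfies $\epsilon_{J\lambda}=\epsilon_\lambda$ and $S_{J\lambda,\lambda'}=\epsilon_{\lambda'}S_{\lambda\lambda'}$. We call $\lambda$ a \emph{Ramond sector} if $\epsilon_\lambda=-1$.

The main example is the Bose subnet of a superconformal net \cite{CKL08}. In that case $L_0-c/24$ is the square of the self-adjoint supercharge in the Ramond representations \cite{CKL08,CHL15}. For $c\ge3/2$, every Ramond sector then has $h_\lambda\ge c/24\ge1/16$.

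\begin{theorem}\label{th:fermi}
Let $\A$ be a modular net with a fermion, and suppose that $h_\lambda\ge1/16$ for all Ramond sectors. Then $c\le3/2$ or $c>61/40$. In particular, no superconformal net with modular Bose subnet has $3/2<c\le61/40$.
\end{theorem}

\begin{proof}
We divide by the character of a free fermion. Consider the Weber functions, labelled as follows:
\[
\ff_{\pm+}=q^{-1/48}\prod_{m\ge1}(1\pm q^{m-1/2}),\qquad
\ff_{+-}=\sqrt2\,q^{1/24}\prod_{m\ge1}(1+q^m).
\]
They are modular functions without zeros in $\HH$. Up to constant factors, $\tau\mapsto-1/\tau$ sends $\ff_{\alpha\beta}$ to $\ff_{\beta\alpha}$, and $\tau\mapsto\tau+1$ sends $\ff_{\alpha\beta}$ to $\ff_{-\alpha\beta,\,\beta}$. Here $-\alpha\beta$ is a product of signs.

Let $P$ be the permutation matrix of $\lambda\mapsto J\lambda$, and let $D=\operatorname{diag}(\epsilon_\lambda)$. The relations above and the symmetry of $S$ give
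\[
PS=SD,\qquad SP=DS,\qquad PTP=-DT,\qquad DT=TD .
\]
Let $E_{\alpha\beta}$ be the space of row vectors $v$ with $vP=\alpha v$ and $vD=\beta v$. Then
\[
E_{\alpha\beta}S=E_{\beta\alpha},\qquad E_{\alpha\beta}T=E_{-\alpha\beta,\,\beta}.
\]
So $\SL$ permutes the spaces $E_{++}$, $E_{-+}$, $E_{+-}$ in the same way as the three Weber functions.

Now put
\[
f:=(\chi_0+\chi_J)/\ff_{++}.
\]
This is a modular function by Proposition \ref{prop:net}. Its numerator is $v\cdot\chi$ with $v\in E_{++}$. Hence, for each $\gamma\in\SL$, we have $f(\gamma\tau)=v'\cdot\chi(\tau)/\ff_{\alpha\beta}(\tau)$ for some $(\alpha,\beta)\neq(-,-)$ and some $v'\in E_{\alpha\beta}$.

If $\beta=+$, all exponents of $f(\gamma\tau)$ are at least $-\frac c{24}+\frac1{48}$. If $\beta=-$, then $v'$ is supported on the Ramond sectors, and all exponents are at least
\[
\frac1{16}-\frac c{24}-\frac1{24}=-\frac c{24}+\frac1{48}.
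\]
This exponent occurs in $f$ itself. Thus $24\,p(f)=c-\frac12$, and the claim follows from \eqref{eq:main}.
\end{proof}

\end{document}
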